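\documentclass[10pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}
\usepackage[hidelinks]{hyperref}
\usepackage[capitalise,nameinlink]{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
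\DeclareMathOperator{\spec}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{spr}
\newcommand{\specess}{\spec_{\mathrm{ess}}}

\title[Local Inverse Theory for Discrete Schr\"odinger Operators]{Sharp Local Inverse Spectral Theory for\\Discrete Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much of the spectral measure of a discrete Schr\"odinger operator can be freely prescribed at the top of its spectrum. Every measure $\nu$ on $(0,2)$ with infinite support and $\int\mathrm d\nu(x)/(x(2-x))\le1$ is exactly the restriction to $(0,\infty)$ of the spectral measure of a Schr\"odinger operator on $\ell^2(\N)$. Neither the length $2$ nor the constant $1$ can be increased. It follows that every cyclic self-adjoint operator whose spectrum has diameter less than $2$ is unitarily equivalent to a spectral part of a bounded Schr\"odinger operator, on $\N$ and on each $\Z^d$. The proof keeps $\nu$ fixed and enforces the Schr\"odinger moment identities by a correction supported elsewhere, which is found by a degree argument. Conversely, we prove Denisov--Rakhmanov and Szeg\H{o} theorems that require only half of the free band. If there is no spectrum above $2$, then an almost everywhere positive spectral density on $(0,2)$ forces the potential to tend to zero, and the Szeg\H{o} condition on $(0,2)$ forces it to be square summable. Together, these results characterize, up to normalization, the spectral measures of $\ell^2$ potentials on compact subintervals of $(0,2)$. In particular, the embedded singular part there is arbitrary.
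\end{abstract}

\maketitle

\section{Introduction}

Inverse spectral theory tells us which spectral phenomena a class of operators can exhibit. Every compactly supported probability measure with infinite support is the spectral measure of a Jacobi matrix. For Schr\"odinger operators on $L^2(0,\infty)$, the theory of Gelfand and Levitan \cite{GL} restricts the spectral measure at high energy and leaves it free on any bounded interval. In both settings, one obtains an operator with given local spectral properties by writing down a measure.

No comparable tool has been available for the discrete Schr\"odinger operator
$$
    (H_Vu)(k)=u(k+1)+u(k-1)+V(k)u(k),
    \qquad k\in\N=\{1,2,\ldots\},\quad u(0)=0,
$$
with real potential $V$. Its spectral measure $\mu_V$, taken with respect to the cyclic vector $\delta_1$, obeys infinitely many nonlinear constraints. Describing these measures is a well-known open problem; see the discussion in \cite{Hur}. In this paper we ask the local question: on which energy windows can $\mu_V$ be prescribed at will? For windows at the top of the spectrum, we show that the critical length is exactly $2$, which is half the length of the free band $[-2,2]$.

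The construction starts from an idea of Colbrook and Coote \cite{CC}. To realize a given singular measure with a smooth potential on the line, they leave it untouched on an encoding interval and satisfy infinitely many moment identities by adding a second measure supported away from that interval. We use the same division of the energy axis to satisfy the identities that single out Schr\"odinger operators among Jacobi matrices. The identities in \cite{CC} are linear, and the correction is an explicit signed measure. Ours are nonlinear and the correction has to be positive, so we obtain it from a topological argument instead.

The value $2$ arises from one elementary fact. If $H_V\le2$, then $2-H_V$ is a sum of rank-one matrices, one for each bond of the lattice, and each of these has norm at least $2$. This keeps half of the eigenvalues of a finite chain out of the window $(0,2)$, where they are available for the correction. It also bounds $H_V$ from above by an operator with symmetric spectrum, which leads to the rigidity results that make the window optimal.

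\subsection{Moment Constraints and Local Data}

Let $\mu$ be the spectral measure of a bounded Jacobi matrix with off-diagonal entries $a_k>0$. Its Hankel determinants are
$$
    D_n(\mu)=\det\left(\int x^{i+j}\dd\mu(x)\right)_{0\le i,j\le n}
    =\prod_{k=1}^n a_k^{2(n+1-k)}.
$$
The matrix is therefore a Schr\"odinger operator precisely when
\begin{equation}
\label{eqn:hankel}
    D_n(\mu)=1,\qquad n=0,1,2,\ldots.
\end{equation}
Each of these equations determines an even moment from the lower moments. They give no direct indication of whether, say, a given Cantor measure can occur inside $\mu$. Given $\nu$ on $(0,2)$, our task is to find a positive measure $\kappa$ on $(-\infty,0]$ for which $\kappa+\nu$ solves \eqref{eqn:hankel}. We work throughout with potentials, so that \eqref{eqn:hankel} is built in and unbounded potentials are covered as well.

\subsection{Summary of Theorems}

All measures are positive Borel measures. We write $\mu'$ for the density of the absolutely continuous part of $\mu$. Adding a constant to $V$ translates $\mu_V$, and replacing $V$ by $-V$ reflects it. The position of the window below is thus only a normalization.

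\subsubsection{Prescribing Half of the Spectral Measure}

For a measure $\nu$ on $(0,2)$, put
$$
    \cE(\nu)=\int_{(0,2)}\frac{\mathrm d\nu(x)}{x(2-x)}.
$$

\begin{theorem}[Prescription on half of the band]
\label{thm:main}
Let $\nu$ be a measure on $(0,2)$ whose support is an infinite set, and suppose that $\cE(\nu)\le1$. Then there exists $V:\N\to\R$ such that
$$
    \mu_V|_{(0,\infty)}=\nu.
$$
If $\nu$ is not purely singular, then $V$ is bounded.
\end{theorem}

No regularity is required of $\nu$. Every finite measure on $(0,2)$ has the same null sets as one with $\cE\le1$, so the size condition places no restriction on spectral type.

\subsubsection{Rigidity Showing the Window Is Sharp}

Although $\nu$ is arbitrary, it strongly constrains the potential.

\begin{theorem}[Rigidity on half of the band]
\label{thm:rigid}
Let $V:\N\to\R$.
\begin{enumerate}
    \item If $\specess(H_V)\subseteq(-\infty,2]$ and $\mu_V'>0$ almost everywhere on $(0,2)$, then $V(k)\to0$ as $k\to\infty$.
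    \item If $\spec(H_V)\subseteq(-\infty,2]$ and
    \begin{equation}
    \label{eqn:szego}
        \int_0^2\frac{\log\mu_V'(x)}{\sqrt{4-x^2}}\dd x>-\infty,
    \end{equation}
    then $V\in\ell^2(\N)$ and the series $\sum_kV(k)$ converges.
\end{enumerate}
\end{theorem}

Nothing is assumed here about negative energies, not even a lower bound on the spectrum. Each of the two theorems shows that the interval in the other is optimal.

\begin{corollary}[Sharpness]
\label{cor:sharp}
The following statements hold.
\begin{enumerate}
    \item The constant $1$ in \cref{thm:main} cannot be increased.
    \item Let $\delta>0$. There is no $V$ for which $\mu_V|_{(-\delta,\infty)}$ has the same null sets as $\1_{(0,2)}(x)\dd x$. Hence \cref{thm:main} has no analogue on a longer interval, even up to equivalence of measures.
    \item Both parts of \cref{thm:rigid} fail if the hypothesis on $\mu_V'$ is omitted on any non-empty open subinterval of $(0,2)$.
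\end{enumerate}
\end{corollary}

\subsubsection{Consequences for Spectral Type}

Combining the two theorems solves the local inverse problem for bounded and for square-summable potentials. The condition $\cE(\nu)<1$ below can always be met by multiplying a finite measure on $I$ by a constant.

\begin{theorem}[Local inverse problem]
\label{thm:local}
Let $I\subset(0,2)$ be a compact interval, and let $\nu$ be any measure on $I$ with $\cE(\nu)<1$.
\begin{enumerate}
    \item There is a bounded potential $V$ with $\mu_V|_I=\nu$.
    \item If $\nu'>0$ almost everywhere on $I$, then $V$ can be chosen to tend to zero.
    \item One can choose $V\in\ell^2(\N)$ if and only if $\int_I\log\nu'(x)\dd x>-\infty$.
\end{enumerate}
\end{theorem}

By translation, part (i) applies to every measure of mass less than $1-\ell^2/4$ on any compact interval of length $\ell<2$.

On $\ell^2(\Z^d)$, let $H_V$ be the adjacency operator plus multiplication by $V$. The \emph{part of $H_V$ in $I$} is its restriction to the range of the spectral projection $\1_I(H_V)$.

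\begin{theorem}[The line and higher-dimensional lattices]
\label{thm:lattice}
Let $\nu$ be a finite measure, and let $X_\nu$ be multiplication by $x$ on $L^2(\nu)$.
\begin{enumerate}
    \item Suppose that $\nu$ is supported in a compact interval $I$ of length less than $2$. For every $d\ge1$, there is a bounded $V:\Z^d\to\R$ such that the part of $H_V$ in $I$ is unitarily equivalent to $X_\nu$.
    \item Suppose that $\nu$ is a singular measure on $(0,2)$. There is $V\in\ell^2(\N)$, and also $V\in\ell^2(\Z)$, such that the singular part of $H_V$ in $(0,2)$ is unitarily equivalent to $X_\nu$.
\end{enumerate}
\end{theorem}

We do not describe the correction $\kappa$, and we make no uniqueness claim. We also leave open the optimal length of a window with spectrum allowed on both sides. It is at least $2$ by \cref{thm:local}. It is at most $4$, because the $L^2$-norms of monic polynomials on a longer interval tend to infinity with the degree, whereas the monic orthogonal polynomials of $\mu_V$ have norm one.

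\subsection{Connections with Previous Work}

The closest work on the inverse problem is that of Hur \cite{Hur}, who identified the canonical systems that come from discrete Schr\"odinger operators. He deduced that their $m$-functions are not dense among those of Jacobi matrices, and offered this as a reason why no inverse theory in terms of spectral measures is known. Mikhaylov and Mikhaylov \cite{MM} characterized the corresponding dynamical inverse data. Like \eqref{eqn:hankel}, these descriptions are global and do not say what $\mu_V$ can be on an interval. For finite matrices, prescribing the eigenvalues by a choice of diagonal is the additive inverse eigenvalue problem. Fixed-point and degree methods for it go back to Hadeler \cite{Hadeler} and Friedland \cite{Friedland}. Real solutions of that problem require the eigenvalues to be sufficiently spread out. We prescribe half of the eigenvalues together with their weights, and allow them to cluster arbitrarily.

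Unusual spectra of discrete Schr\"odinger operators have mostly been produced by direct constructions. Examples include dense or prescribed sets of embedded eigenvalues \cite{NY,Liu}, with recent optimal bounds in \cite{CLL}, and spectral measures of fractional dimension \cite{JL,Zlatos}. Kiselev \cite{Kiselev} constructed embedded singular continuous spectrum in the continuum and noted that his method extends to the lattice. In these works a singular continuous measure is an output of the construction and is not given in advance. Denisov \cite{Denisov03} used inverse theory to embed singular measures for $L^2$ potentials in the continuum. Killip and Simon \cite{KS} then showed that the singular part on $[-2,2]$ is arbitrary for Hilbert--Schmidt perturbations of the free Jacobi matrix, where the off-diagonal entries may vary. \Cref{thm:local}(iii) is a local counterpart of their theorem with all off-diagonal entries equal to one. By a theorem of Damanik and Killip \cite{DK}, our $\ell^2$ examples on $\N$ with embedded singular spectrum have infinitely many eigenvalues outside $[-2,2]$. All of them lie below $-2$.

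The Denisov--Rakhmanov theorem \cite{Denisov04} and the classical Szeg\H{o} theorem (see \cite[Theorem 4]{KS}) yield the conclusions of \cref{thm:rigid} from hypotheses on all of $[-2,2]$ and at both spectral edges. For Jacobi matrices these hypotheses cannot be halved. For Schr\"odinger operators, Damanik, Hundertmark, Killip, and Simon \cite{DHKS} proved that $\specess(H_V)\subseteq[-2,2]$ implies $V\to0$, which again uses both edges. Our proofs use several known ingredients. The bond decomposition is the usual ground state representation, and ratios of solutions at the band edges also appear in \cite{DK}. The algebra of two projections is taken from \cite{ASS}, and the use of Jensen's inequality is standard in Szeg\H{o} theory. The route to Denisov--Rakhmanov theorems through reflectionless limits is due to Remling \cite{Remling}, and the holomorphic continuation of reflectionless $m$-functions can be found, for example, in \cite{HMR}.

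\subsection{Outline of the Paper}

\Cref{sec:prelim} collects the results we quote and introduces the bond decomposition. \Cref{sec:prescribe} solves the inverse problem for finite chains and proves \cref{thm:main}. In \cref{sec:rigid} we establish a trace inequality and derive \cref{thm:rigid} and \cref{cor:sharp} from it. \Cref{thm:local,thm:lattice} are proved in \cref{sec:conseq}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Spectral Measures}

We refer to \cite{Teschl} for standard facts about Jacobi matrices. The Borel transform of a finite measure is $m_\mu(z)=\int(x-z)^{-1}\dd\mu(x)$. \emph{Vague} convergence is tested against continuous functions that vanish at infinity.

For $V\in\R^L$, the \emph{chain} $H_V$ is the $L\times L$ matrix with diagonal $V$, ones on the two adjacent diagonals, and zeros elsewhere. Its eigenvalues $E_1>\cdots>E_L$ are simple. If $u_j$ are real normalized eigenvectors, then the \emph{weights} $w_j=u_j(1)^2$ are positive and $\mu_V=\sum_jw_j\delta_{E_j}$. We write $H_V<2$ when $E_1<2$.

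For $V:\N\to\R$, the operator $H_V$ is self-adjoint on the domain of multiplication by $V$. Let $H_{(j,l]}$ be its truncation to $\{j+1,\ldots,l\}$. The polynomials $P_L(E)=\det(E-H_{(0,L]})$ satisfy
\begin{equation}
\label{eqn:poly}
    P_L=(E-V(L))P_{L-1}-P_{L-2},\qquad P_0=1,\quad P_{-1}=0,
    \qquad\int P_L^2\dd\mu_V=1.
\end{equation}
We quote two results. The first is the half-line form of the high-barrier theorem, which follows from the whole-line form by even reflection.

\begin{proposition}[Simon--Spencer \cite{SS}]
\label{prop:SS}
If $V:\N\to\R$ is unbounded, then $\mu_V$ is purely singular.
\end{proposition}

\begin{proposition}[Killip--Simon {\cite[Theorem 1]{KS}}]
\label{prop:KS}
If $V\in\ell^2(\N)$, then
$$
    \int_{-2}^2\sqrt{4-x^2}\,\log\mu_V'(x)\dd x>-\infty.
$$
\end{proposition}

\subsection{Infinite Barriers}

For compactness arguments we allow potentials with values in $[-\infty,\infty)$. A \emph{block} of such a $V$ is a maximal interval of sites on which $V$ is finite, and $H_V$ is the direct sum of the Schr\"odinger operators on the blocks. We let $\mu_V$ be the spectral measure of $\delta_1$ if $V(1)$ is finite, and put $\mu_V=0$ otherwise. A chain may be regarded as a potential on $\N$ that equals $-\infty$ beyond its last site.

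\begin{lemma}
\label{lem:continuity}
Suppose that $V^{(i)}\to V$ pointwise in $[-\infty,\infty)$. Then $\mu_{V^{(i)}}\to\mu_V$ vaguely. If $V^{(i)}\in\R^L$ for a fixed $L$ and $V$ has $r$ finite entries, then the $r$ largest eigenvalues of $H_{V^{(i)}}$ converge to the eigenvalues of $H_V$, counted with multiplicity, and the others tend to $-\infty$.
\end{lemma}

\begin{proof}
Let $\operatorname{Im}z>2$. Let $D$ be multiplication by $(V(k)-z)^{-1}$, interpreted as zero when $V(k)=-\infty$, and let $H_0$ be the free operator. Then
$$
    (H_V-z)^{-1}\oplus0=\sum_{j=0}^\infty(-1)^jD(H_0D)^j.
$$
The series converges in norm, uniformly in $V$, and each term is strongly continuous in $V$. Hence the Borel transforms converge for $\operatorname{Im}z>2$, which gives vague convergence. For fixed $L$, the resolvents converge in norm, so their eigenvalues converge with multiplicity. The second assertion follows because the matrices $H_{V^{(i)}}$ are uniformly bounded above.
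\end{proof}

\subsection{Reflectionless Operators}

Let $V:\Z\to\R$ be bounded. Denote by $m_k^+$ the Borel transform of the spectral measure of $\delta_{k+1}$ for the truncation of $H_V$ to $\{k+1,k+2,\ldots\}$. Define $m_k^-$ in the same way from $\delta_k$ and $\{\ldots,k-1,k\}$. Then
\begin{equation}
\label{eqn:riccati}
    \frac1{m_{k-1}^+(z)}=V(k)-z-m_k^+(z),
    \qquad
    \frac1{m_k^-(z)}=V(k)-z-m_{k-1}^-(z),
\end{equation}
and
\begin{equation}
\label{eqn:green}
    \ip{(H_V-z)^{-1}\delta_0}{\delta_0}=\frac1{V(0)-z-m_0^+(z)-m_{-1}^-(z)}.
\end{equation}

\begin{definition}
The operator $H_V$ is \emph{reflectionless} on a Borel set $S$ if $m_k^+(x+i0)\,\overline{m_k^-(x+i0)}=1$ for all $k$ and almost every $x\in S$. A \emph{right limit} of a bounded potential on $\N$ is a pointwise limit on $\Z$ of translates $V(\cdot+k_i)$ with $k_i\to\infty$.
\end{definition}

\begin{proposition}[{\cite[Theorem 1.4]{Remling}} and \cite{LS}]
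\label{prop:remling}
Let $V:\N\to\R$ be bounded, and let $\widetilde V$ be a right limit. Then $H_{\widetilde V}$ is reflectionless on $\{x:\mu_V'(x)>0\}$, and $\spec(H_{\widetilde V})\subseteq\specess(H_V)$.
\end{proposition}

\subsection{The Bond Decomposition}

Given $t_k>0$, let $B_k$ act as
$$
    \begin{pmatrix}t_k&-1\\-1&t_k^{-1}\end{pmatrix}
$$
on the sites $\{k,k+1\}$ and as zero elsewhere. This matrix has rank one, so
\begin{equation}
\label{eqn:bond}
    B_k=(2+\tau(t_k))\Pi_k,
    \qquad
    \tau(t):=t+\frac1t-2=\frac{(t-1)^2}{t}\ge0,
\end{equation}
where $\Pi_k$ is a rank-one orthogonal projection.

\begin{lemma}
\label{lem:bond}
The following statements hold.
\begin{enumerate}
    \item If $V\in\R^L$ and $H_V<2$, then there are $s,t_1,\ldots,t_{L-1}>0$ such that
    $$
        2-H_V=s\,\delta_1\delta_1^*+\sum_{k=1}^{L-1}B_k.
    $$
    \item Let $V$ be a bounded potential on $\N$ or on $\Z$ with $H_V\le2$. Then there are $t_k>0$, bounded above and away from zero, such that
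    \begin{equation}
    \label{eqn:Vt}
        V(k)=2-t_k-t_{k-1}^{-1}
    \end{equation}
    for all $k$. On $\N$, the last term is omitted when $k=1$.
    \item If \eqref{eqn:Vt} holds, then $2-H_{(j,l]}\ge\sum_{j<k<l}B_k$ for every truncation.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $\psi=(2-H_V)^{-1}\delta_1$. By Cramer's rule, $\psi(k)=\det(2-H_{(k,L]})/\det(2-H_V)>0$. Set $s=1/\psi(1)$ and $t_k=\psi(k+1)/\psi(k)$, so that $B_k\psi=0$. The two sides of the claimed identity have the same off-diagonal entries and both map $\psi$ to $\delta_1$. Since $\psi$ has no zero entry, their diagonals agree.

For (ii) on $\N$, the largest eigenvalue of $H_{(0,L]}$ is at most $2$ and strictly increasing in $L$. Hence $P_L(2)>0$, and \eqref{eqn:poly} gives \eqref{eqn:Vt} with $t_k=P_k(2)/P_{k-1}(2)$. It follows that $t_k\le2-V(k)$ and $t_k^{-1}\le2-V(k+1)$. On $\Z$, apply this to the truncation to $\{-N,-N+1,\ldots\}$, and use these bounds to pass to a pointwise limit along a subsequence as $N\to\infty$.

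In (iii), the difference of the two sides is a non-negative diagonal matrix supported on the two end sites.
\end{proof}

\section{Prescribing the Spectral Measure}
\label{sec:prescribe}

\subsection{Roadmap of the Construction}

A measure with $n$ atoms has $2n$ parameters, and so does a chain of length $2n$. We therefore study the continuous map
$$
    F:\R^{2n}\to\R^{2n},
    \qquad
    F(V)=(E_1,\ldots,E_n,w_1,\ldots,w_n),
$$
which records the upper half of the eigenvalues of $H_V$ and their weights. The target region is
$$
    \cT_n=\left\{(E,w):2>E_1>\cdots>E_n>0,\quad w_j>0,\quad\sum_{j=1}^n\frac{w_j}{E_j(2-E_j)}<1\right\}.
$$
This set is open. It is connected, since the variables $E_j$ and $w_j/(E_j(2-E_j))$ identify it with a product of two open simplices. We identify $(E,w)$ with the measure $\sum_jw_j\delta_{E_j}$, and set $\cU_n=F^{-1}(\cT_n)$.

We first show that $F:\cU_n\to\cT_n$ is proper, so that it has a Brouwer degree. We then compute the degree in a regime where the odd sites are high barriers. There the even sites behave like a Jacobi matrix with adjustable off-diagonal entries, and the degree is $\pm1$. Thus $F$ maps $\cU_n$ onto $\cT_n$. Since the condition $\cE<1$ does not depend on $n$, we can then pass to the limit. For the properties of the degree used below, see \cite[Chapter 1]{Deimling}.

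\subsection{Counting Positive Eigenvalues}

\begin{lemma}
\label{lem:count}
Let $V\in\R^L$, and suppose that $H=H_V<2$.
\begin{enumerate}
    \item At least $\lfloor L/2\rfloor$ eigenvalues of $H$ are negative.
    \item If $L=2n-1$ and $H$ has $n$ positive eigenvalues, then $\cE(\mu_V|_{(0,2)})\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\varepsilon>0$ with $H+\varepsilon<2$. Applying \cref{lem:bond}(i) to $H+\varepsilon$ gives
$$
    2-\varepsilon-H\ge B_1+B_3+\cdots.
$$
The $\lfloor L/2\rfloor$ summands act on disjoint pairs of sites. By \eqref{eqn:bond}, the right-hand side has $\lfloor L/2\rfloor$ eigenvalues in $[2,\infty)$, and the min--max principle proves (i).

For (ii), apply \cref{lem:bond}(i) to $H$ itself. The equations
$$
    B_1u=B_3u=\cdots=B_{2n-3}u=0
$$
are $n-1$ linear conditions, so they have a non-zero real solution of the form $u=\sum_{j=1}^nc_ju_j$. For this vector,
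$$
    (2-H)u=Cu,
    \qquad
    C:=s\,\delta_1\delta_1^*+B_2+B_4+\cdots+B_{2n-2}.
$$
The summands of $C$ act on disjoint sets of sites, and $B_k(2-B_k)\le0$ by \eqref{eqn:bond}. Since $H(2-H)=2(2-H)-(2-H)^2$, we obtain
$$
    q:=\sum_{j=1}^nc_j^2E_j(2-E_j)
    =2\ip{Cu}{u}-\|Cu\|^2
    =\ip{C(2-C)u}{u}
    \le s(2-s)u(1)^2\le u(1)^2.
$$
On the other hand, the Cauchy--Schwarz inequality gives
$$
    u(1)^2=\Bigl(\sum_{j=1}^nc_ju_j(1)\Bigr)^2\le q\sum_{j=1}^n\frac{w_j}{E_j(2-E_j)}.
$$
As $q>0$, the last sum is at least $1$.
\end{proof}

By \cref{lem:count}(i), every $V\in\cU_n$ satisfies
\begin{equation}
\label{eqn:split}
    \mu_V=\kappa(V)+F(V),
\end{equation}
where the measure $\kappa(V)=\sum_{j>n}w_j\delta_{E_j}$ is supported in $(-\infty,0)$ and depends continuously on $V$. Moreover, $V(k)\le E_1<2$ for all $k$.

\begin{proposition}
\label{prop:proper}
If $K\subset\cT_n$ is compact, then $F^{-1}(K)$ is compact.
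\end{proposition}

\begin{proof}
Let $V^{(i)}\in F^{-1}(K)$. Along a subsequence, $V^{(i)}\to V\in[-\infty,2]^{2n}$ and $F(V^{(i)})\to y\in K$. By \eqref{eqn:split} and \cref{lem:continuity}, we have $\mu_V|_{(0,\infty)}=y$. In particular, the first site belongs to a block, say of length $L\le2n$. The spectrum of this block is the support of $\mu_V$. It therefore lies below $2$ and contains exactly $n$ positive points. \Cref{lem:count}(i) gives $L\ge2n-1$. Since $\cE(y)<1$, \cref{lem:count}(ii) excludes $L=2n-1$. Thus $V\in\R^{2n}$ and $F(V)=y$.
\end{proof}

For $y\in\cT_n$, let $\deg(F,y)$ be the Brouwer degree of $F$ at $y$ on any bounded open set containing $F^{-1}(y)$. Applying \cref{prop:proper} to a path in $\cT_n$ shows that this integer does not depend on $y$.

\subsection{Computing the Degree}

For $a\in(0,\infty)^n$ and $b\in\R^n$, let $J(a,b)$ be the Jacobi matrix with diagonal $b_1,\ldots,b_n$ and off-diagonal entries $a_2,\ldots,a_n$. Let $x_1>\cdots>x_n$ be its eigenvalues, with normalized eigenvectors $v_i$, and define
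$$
    F_0(a,b)=(x,p),\qquad p_i=a_1^2v_i(1)^2.
$$
By the classical inverse theory of finite Jacobi matrices, $F_0$ is a homeomorphism onto $\{(x,p):x_1>\cdots>x_n,\ p_i>0\}$.

For $\varepsilon>0$, define $V=\Phi_\varepsilon(a,b)\in\R^{2n}$ by
$$
    V(2j-1)=1-\frac1{\varepsilon a_j},
    \qquad
    V(2j)=1+\varepsilon(b_j-a_j-a_{j+1}),
    \qquad1\le j\le n,
$$
where $a_{n+1}=0$. The map $\Phi_\varepsilon$ is a homeomorphism onto the set of potentials that are less than $1$ at all odd sites. Define $F_\varepsilon(a,b)=(x,p)$ by
$$
    E_i=1+\varepsilon x_i,\qquad w_i=\varepsilon^2p_i,
    \qquad\text{where }(E,w)=F(\Phi_\varepsilon(a,b)).
$$
Finally, put $V^\circ=(-\infty,1,-\infty,1,\ldots,-\infty,1)$. In the next lemma, $a$ and $b$ are not assumed to remain bounded.

\begin{lemma}
\label{lem:barrier}
Let $\varepsilon\to0$ along a sequence, and let $(a,b)$ depend on $\varepsilon$ in such a way that $\Phi_\varepsilon(a,b)\to V^\circ$. Write $F_\varepsilon(a,b)=(x,p)$. Then there are vectors $v_1,\ldots,v_n\in\R^n$, depending on $\varepsilon$, with
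\begin{equation}
\label{eqn:effective}
    \ip{v_i}{v_j}=\delta_{ij}+o(1),
    \qquad
    J(a,b)v_i=x_i(v_i+o(1)),
    \qquad
    p_i=a_1^2v_i(1)^2(1+o(1)).
\end{equation}
\end{lemma}

\begin{proof}
The hypothesis gives $\varepsilon a_j\to0$, and \cref{lem:continuity} gives $E_i\to1$ for $i\le n$. Let $v_i(j)=u_i(2j)$, with $v_i(0)=v_i(n+1)=0$. Fix $i$ and set
$$
    \widetilde a_j=\frac{a_j}{1+\varepsilon a_j(E_i-1)}.
$$
Then $\widetilde a_j=a_j(1+o(1))$. Since $E_i-1=\varepsilon x_i$, we also have
$$
    \widetilde a_j-a_j=-x_i\frac{(\varepsilon a_j)^2}{1+\varepsilon a_j(E_i-1)}=x_i\,o(1).
$$
The eigenvalue equation at the site $2j-1$ reads
$$
    u_i(2j-1)=\varepsilon\widetilde a_j\bigl(v_i(j-1)+v_i(j)\bigr).
$$
Thus the odd entries of $u_i$ tend to zero, which proves the first relation in \eqref{eqn:effective}. The case $j=1$ proves the third. Substituting into the eigenvalue equation at the site $2j$ and dividing by $\varepsilon$ gives
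$$
    \widetilde a_jv_i(j-1)+\widetilde a_{j+1}v_i(j+1)
    +\bigl(b_j+\widetilde a_j-a_j+\widetilde a_{j+1}-a_{j+1}\bigr)v_i(j)=x_iv_i(j).
$$
Replacing $\widetilde a$ by $a$ changes the left-hand side by $x_i\,o(1)$, and the second relation follows.
\end{proof}

\begin{proposition}
\label{prop:degree}
For every $y\in\cT_n$, we have $\deg(F,y)=\pm1$.
\end{proposition}

\begin{proof}
Fix $(a^*,b^*)$ and an open ball $\mathcal B$ about it whose closure lies in $(0,\infty)^n\times\R^n$. Write $F_0(a^*,b^*)=(x^*,p^*)$. For small $\varepsilon$, the point $y_\varepsilon$ with coordinates $E_i=1+\varepsilon x_i^*$ and $w_i=\varepsilon^2p_i^*$ belongs to $\cT_n$. It suffices to compute $\deg(F,y_\varepsilon)$.

We first show that $F_\varepsilon\to F_0$ uniformly on $\overline{\mathcal B}$. Let $\varepsilon\to0$ and $(a,b)\to(a',b')$ in $\overline{\mathcal B}$. Then $\Phi_\varepsilon(a,b)\to V^\circ$, so \eqref{eqn:effective} holds. The matrices $J(a,b)$ are bounded, and hence so are the numbers $x_i$. Along any subsequence on which all $x_i$ and $v_i$ converge, the limits form an orthonormal eigenbasis of $J(a',b')$, with the eigenvalues in decreasing order. Therefore $F_\varepsilon(a,b)\to F_0(a',b')$, and uniform convergence follows by compactness.

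We next show that $F^{-1}(y_\varepsilon)\subset\Phi_\varepsilon(\mathcal B)$ for small $\varepsilon$. Suppose that $F(V_\varepsilon)=y_\varepsilon$ along a sequence $\varepsilon\to0$, and let $V\in[-\infty,2]^{2n}$ be a limit point of $V_\varepsilon$. By \cref{lem:continuity}, the number $1$ is an eigenvalue of $H_V$ of multiplicity at least $n$. Each block has simple spectrum, so at least $n$ blocks have this eigenvalue. None of them contains the first site, because \eqref{eqn:split} gives $\mu_V((0,\infty))=0$. Each of them is therefore preceded by a site at which $V=-\infty$. There are only $2n$ sites, so these blocks are the single sites $2,4,\ldots,2n$, and $V=V^\circ$.

Hence $V_\varepsilon\to V^\circ$. For small $\varepsilon$ we can write $V_\varepsilon=\Phi_\varepsilon(a,b)$, and \eqref{eqn:effective} holds with $(x,p)=(x^*,p^*)$. The first two relations show that $J(a,b)$ is bounded. Summing the third over $i$ gives $a_1^2\to\sum_ip_i^*=(a_1^*)^2$. Any limit point of $J(a,b)$ is thus a symmetric tridiagonal matrix with non-negative off-diagonal entries, for which $\delta_1$ has the same spectral measure as for $J(a^*,b^*)$. This measure has $n$ atoms, so the off-diagonal entries are positive and the limit point equals $J(a^*,b^*)$. Consequently $(a,b)\to(a^*,b^*)$, which proves the inclusion.

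The maps $F$ and $F_\varepsilon$ differ by homeomorphisms of the domain and of the range. For small $\varepsilon$, the two steps above give
$$
    |\deg(F,y_\varepsilon)|
    =|\deg(F_\varepsilon,\mathcal B,(x^*,p^*))|
    =|\deg(F_0,\mathcal B,(x^*,p^*))|=1,
$$
where the last equality holds because $F_0$ is a homeomorphism.
\end{proof}

\begin{corollary}
\label{cor:coincidence}
Let $K\subset\cT_n$ be non-empty, compact, and convex, and let $G:\cU_n\to K$ be continuous. Then $F(V)=G(V)$ for some $V\in\cU_n$. In particular, $F(\cU_n)=\cT_n$.
\end{corollary}

\begin{proof}
By \cref{prop:proper}, there is a bounded open set $O\supset F^{-1}(K)$ with $\overline O\subset\cU_n$. Fix $y\in K$. For $0\le\theta\le1$, every zero of $F-(1-\theta)y-\theta G$ lies in $F^{-1}(K)$, and hence not on $\partial O$. Thus $\deg(F-G,O,0)=\deg(F,y)\ne0$.
\end{proof}

\subsection{The Infinite Chain}

For the application to the whole line, we let the prescribed measure depend on the correction. Let $\cP$ be the set of measures on $(-\infty,0]$ with mass at most $1$. It is compact and metrizable in the vague topology.

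\begin{proposition}
\label{prop:infinite}
Let $\sigma$ be a measure on $(0,2)$ with infinite support, and let $\Lambda\ge1$ satisfy $\Lambda\cE(\sigma)\le1$. Let $\kappa\mapsto\Psi_\kappa$ be a continuous map from $\cP$ to $C([0,2])$ with $1\le\Psi_\kappa\le\Lambda$. Then there exist $V:\N\to\R$ and $\kappa\in\cP$ such that
$$
    \mu_V=\kappa+\Psi_\kappa\sigma.
$$
\end{proposition}

\begin{proof}
Approximate the finite measure $\sigma/(x(2-x))$ weakly by non-zero, finitely supported measures on $(0,2)$ of strictly smaller mass, and multiply these by $x(2-x)$. This gives finitely supported measures $\sigma_i\to\sigma$ with $\Lambda\cE(\sigma_i)<1$.

If $\sigma_i$ has $n$ atoms, then $K=\{f\sigma_i:1\le f\le\Lambda\}$ is a compact convex subset of $\cT_n$. Apply \cref{cor:coincidence} with $G(V)=\Psi_{\kappa(V)}\sigma_i$. By \eqref{eqn:split}, we obtain a chain $V^{(i)}$ and $\kappa_i\in\cP$ with
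$$
    \mu_{V^{(i)}}=\kappa_i+\Psi_{\kappa_i}\sigma_i.
$$
Extend $V^{(i)}$ to $\N$ by $-\infty$. Along a subsequence, $V^{(i)}\to V$ in $[-\infty,2]^{\N}$ and $\kappa_i\to\kappa$ in $\cP$. Then $\Psi_{\kappa_i}\to\Psi_\kappa$ uniformly, and \cref{lem:continuity} gives $\mu_V=\kappa+\Psi_\kappa\sigma$. If $V$ took the value $-\infty$, then $\mu_V$ would have finite support. Hence $V$ is real-valued.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Apply \cref{prop:infinite} with $\sigma=\nu$, $\Lambda=1$, and $\Psi_\kappa=1$. If $\nu$ is not purely singular, then $V$ is bounded by \cref{prop:SS}.
\end{proof}

\section{Rigidity on Half of the Band}
\label{sec:rigid}

Both parts of \cref{thm:rigid} follow from an inequality that controls the numbers $\tau(t_k)$ by the characteristic polynomial on $(0,2)$ alone.

\subsection{A Trace Inequality}

Define a probability measure $\omega$ and its logarithmic potential by
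$$
    \mathrm d\omega(E)=\1_{(0,2)}(E)\frac{2\dd E}{\pi\sqrt{4-E^2}},
    \qquad
    W(x)=\int\log|x-E|\dd\omega(E).
$$

\begin{lemma}
\label{lem:W}
The function $W$ is odd on $[-2,2]$, and $0<W(-2)<\log4$. If $R\ge2$ and $-R\le x\le y\le2$, then
$$
    W(x)-W(y)\ge\frac{y-x}{R+2}.
$$
\end{lemma}

\begin{proof}
The density of $\omega$ lies in $L^{3/2}$, so $W$ is continuous. The equilibrium potential of $[-2,2]$ vanishes on that interval, and therefore
$$
    W(x)+W(-x)=2\int_{-2}^2\frac{\log|x-E|}{\pi\sqrt{4-E^2}}\dd E=0,
    \qquad|x|\le2.
$$
The bounds on $W(-2)=\int\log(2+E)\dd\omega(E)$ are immediate. For $-R\le x<0$, we have $W'(x)=-\int(E-x)^{-1}\dd\omega(E)\le-1/(R+2)$. By oddness, the same bound holds on $(0,2)$.
\end{proof}

\begin{proposition}
\label{prop:trace}
Let $H$ be a chain of length $L$ with $H\ge-R$, where $R\ge2$. Suppose that $2-H\ge\sum_{k=1}^{L-1}B_k$ for some $t_1,\ldots,t_{L-1}>0$. Then
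$$
    \sum_{k=1}^{L-1}\tau(t_k)
    \le(R+2)\left(\log4+\int\log|\det(E-H)|\dd\omega(E)\right).
$$
\end{proposition}

\begin{proof}
The sums $P=\Pi_1+\Pi_3+\cdots$ and $Q=\Pi_2+\Pi_4+\cdots$ are orthogonal projections. Set $X=1-P-Q$ and $Y=P-Q$. A direct calculation gives
$$
    XY+YX=0,\qquad X^2+Y^2=1.
$$
Hence $\|X\|\le1$. For $|\lambda|<1$, the matrix $Y$ maps the $\lambda$-eigenspace of $X$ injectively into the $(-\lambda)$-eigenspace. The eigenvalues of $\widetilde H=2X$ in $(-2,2)$ are thus symmetric about zero. Also, $\widetilde H$ is tridiagonal with non-zero off-diagonal entries, so its eigenvalues are simple. By \cref{lem:W}, the eigenvalues in $(-2,2)$ contribute zero to $\tr W(\widetilde H)$, and
$$
    \tr W(\widetilde H)\ge W(2)>-\log4.
$$
By the hypothesis and \eqref{eqn:bond},
$$
    \widetilde H-H=(2-H)-2\sum_{k=1}^{L-1}\Pi_k\ge\sum_{k=1}^{L-1}\tau(t_k)\Pi_k\ge0.
$$
The ordered eigenvalues of the two matrices therefore satisfy $-R\le E_j\le\widetilde E_j\le2$. Applying \cref{lem:W} to each pair yields
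$$
    \tr W(H)-\tr W(\widetilde H)
    \ge\frac{\tr(\widetilde H-H)}{R+2}
    \ge\frac1{R+2}\sum_{k=1}^{L-1}\tau(t_k).
$$
Since $\tr W(H)=\int\log|\det(E-H)|\dd\omega(E)$, the result follows.
\end{proof}

\subsection{The Szeg\H{o} Condition}

\begin{proof}[Proof of \cref{thm:rigid}\textup{(ii)}]
By \cref{prop:SS}, $V$ is bounded. Write the absolutely continuous part of $\mu_V$ on $(0,2)$ as $f\dd\omega$. Condition \eqref{eqn:szego} is equivalent to $\log f\in L^1(\omega)$. Jensen's inequality and \eqref{eqn:poly} give
$$
    2\int\log|P_L|\dd\omega+\int\log f\dd\omega\le\log\int P_L^2f\dd\omega\le0.
$$
Thus $\int\log|P_L|\dd\omega$ is bounded above, uniformly in $L$. Take $t_k$ from \cref{lem:bond}(ii). By \cref{lem:bond}(iii), \cref{prop:trace} applies to $H_{(0,L]}$ with $R=2+\|V\|_\infty$, and gives $\sum_k\tau(t_k)<\infty$. The $t_k$ are bounded above and away from zero, so the sequences $t_k-1$ and $t_k^{-1}-1$ belong to $\ell^2$. By \eqref{eqn:Vt}, so does $V$. Finally,
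$$
    \sum_{k=1}^LV(k)=2-t_L-\sum_{k=1}^{L-1}\tau(t_k),
$$
which converges as $L\to\infty$.
\end{proof}

\subsection{Reflectionless Limits}

Let $\varrho$ be the hyperbolic distance on the upper half-plane $\C_+$, with line element $|\mathrm dz|/\operatorname{Im}z$. A matrix $T\in\mathrm{SL}_2(\R)$ acts isometrically on $\C_+$ by M\"obius transformations. Its norm and spectral radius satisfy
\begin{equation}
\label{eqn:hyperbolic}
    2\log\|T\|=\varrho(i,T\cdot i),
    \qquad
    0\le2\log\spr T\le\varrho(\zeta,T\cdot\zeta)\quad\text{for all }\zeta\in\C_+.
\end{equation}
The first relation follows from the singular value decomposition, and the second follows from the first by conjugation. For $V:\Z\to\R$, define
$$
    A_k(E)=\begin{pmatrix}V(k)-E&-1\\1&0\end{pmatrix},
    \qquad
    T_{j,l}(E)=A_l(E)\cdots A_{j+1}(E).
$$
The upper left entry of $T_{j,l}(E)$ is $\det(H_{(j,l]}-E)$.

\begin{lemma}
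\label{lem:section}
Let $V:\Z\to\R$ be bounded, and let $H_V$ be reflectionless on $(0,2)$. There are points $M_k(E)\in\C_+$, for $k\in\Z$ and $E\in(0,2)$, and a function $\Theta\in L^1(\omega)$ such that:
\begin{enumerate}
    \item $M_k(E)=A_k(E)\cdot M_{k-1}(E)$;
    \item $\log\|T_{j,l}(E)\|\le\Theta(E)$ for all $j<l$;
    \item if $V(k)\to0$ as $|k|\to\infty$, then $M_k(E)$ has the same limit in $\C_+$ as $k\to+\infty$ and as $k\to-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $M_k(z)=m_k^+(z)$ for $\operatorname{Im}z>0$, and $M_k(z)=1/m_k^-(z)$ for $\operatorname{Im}z<0$. In both cases $M_k(z)\in\C_+$. The Cayley transform $(M_k-i)/(M_k+i)$ is bounded by $1$. By the reflectionless condition, its boundary values from the two half-planes agree almost everywhere on $(0,2)$. Morera's theorem extends it holomorphically to $\Omega=(\C\setminus\R)\cup(0,2)$, where its modulus is less than $1$ by the maximum principle. Hence $M_k$ extends to a holomorphic map $\Omega\to\C_+$. By \eqref{eqn:riccati}, $M_k=V(k)-z-1/M_{k-1}$, which proves (i).

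We have $|M_k(i)|\le1$ and $\operatorname{Im}M_k(i)\ge(1+\|H_V\|^2)^{-1}$, so the points $M_k(i)$ lie in a compact subset of $\C_+$. The Schwarz--Pick lemma gives $|M_k'(z)|/\operatorname{Im}M_k(z)\le2/\operatorname{dist}(z,\partial\Omega)$. Integrating along the segments from $i$ to $1$ and from $1$ to $E$, we find
\begin{equation}
\label{eqn:theta}
    \varrho(i,M_k(E))\le\Theta(E):=C+2\left|\log\min\{E,2-E\}\right|,
\end{equation}
with $C$ independent of $k$ and $E$. Clearly $\Theta\in L^1(\omega)$. Since $T_{j,l}\cdot M_j=M_l$, the triangle inequality gives $\varrho(i,T_{j,l}\cdot i)\le2\Theta$. This proves (ii).

Under the hypothesis of (iii), \cref{lem:continuity} shows that $M_k$ converges on $\C_+$ to the free $m$-function as $|k|\to\infty$. By Vitali's theorem, the Cayley transforms converge on the connected set $\Omega$. The limit of $M_k(E)$ lies in $\C_+$ by \eqref{eqn:theta}.
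\end{proof}

The next proof uses \cref{prop:trace} twice. The first application gives decay. The second, to periodic approximants, removes the additive constant.

\begin{proposition}
\label{prop:reflectionless}
Let $V:\Z\to\R$ be bounded. If $H_V\le2$ and $H_V$ is reflectionless on $(0,2)$, then $V=0$.
\end{proposition}

\begin{proof}
Take $t_k$ from \cref{lem:bond}(ii), and set $R=\sup_kt_k+\sup_kt_k^{-1}\ge2$. All chains in this proof are bounded below by $-R$. By \cref{prop:trace} and \cref{lem:section}(ii),
$$
    \sum_{j<k<l}\tau(t_k)\le(R+2)\left(\log4+\int\Theta\dd\omega\right)
    \qquad\text{for all }j<l.
$$
Hence $t_k\to1$ and $V(k)\to0$ as $|k|\to\infty$.

Extend $t_{-N+1},\ldots,t_N$ to a sequence of period $2N$, and define a periodic potential $V_N$ from it by \eqref{eqn:Vt}. On $\{-N+1,\ldots,N\}$, the potentials $V_N$ and $V$ agree except at the first site, where
$$
    \eta_N:=V_N(-N+1)-V(-N+1)=t_{-N}^{-1}-t_N^{-1}\longrightarrow0.
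$$
Let $S_N(E)$ be the transfer matrix of $V_N$ over this period. It is the product of $T_{-N+1,N}(E)$ and one uniformly bounded factor. Thus $0\le\log\|S_N\|\le\Theta+C'$ on $(0,2)$, with $C'$ independent of $N$.

By \cref{lem:bond}(iii), \cref{prop:trace} applies to $r$ consecutive periods of $V_N$, and gives
$$
    (r-1)\sum_{-N<k\le N}\tau(t_k)\le(R+2)\left(\log4+\int\log\|S_N(E)^r\|\dd\omega(E)\right).
$$
Divide by $r$ and let $r\to\infty$. By dominated convergence,
\begin{equation}
\label{eqn:periodic}
    \sum_{-N<k\le N}\tau(t_k)\le(R+2)\int\log\spr S_N(E)\dd\omega(E).
\end{equation}
Fix $E\in(0,2)$, and define $\zeta_N\in\C_+$ by $1/\zeta_N=1/M_{-N}(E)+\eta_N$. The first one-step matrix of $V_N$ maps $\zeta_N$ to $M_{-N+1}(E)$, so $S_N(E)\cdot\zeta_N=M_N(E)$. By \cref{lem:section}(iii), the points $\zeta_N$ and $M_N(E)$ have the same limit in $\C_+$. Hence \eqref{eqn:hyperbolic} gives $\log\spr S_N(E)\to0$. By dominated convergence again, the right-hand side of \eqref{eqn:periodic} tends to zero as $N\to\infty$. Therefore $t_k=1$ for every $k$, and $V=0$.
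\end{proof}

\begin{proof}[Proof of \cref{thm:rigid}\textup{(i)}]
By \cref{prop:SS}, $V$ is bounded. By \cref{prop:remling}, every right limit of $V$ satisfies the hypotheses of \cref{prop:reflectionless}, and so vanishes. A bounded sequence that does not tend to zero has a non-zero right limit. Hence $V(k)\to0$.
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of \cref{cor:sharp}]
Let $c>1$. A uniform measure of mass $(1+c)/2$ on a sufficiently short interval about $1$ satisfies $\cE\le c$. It is not the restriction of a probability measure, which proves (i).

A potential as in (ii) would satisfy the hypotheses of \cref{thm:rigid}(i). It would then tend to zero, and Weyl's theorem would give $\specess(H_V)=[-2,2]$. This contradicts $\mu_V((-\delta,0))=0$.

For (iii), let $J\subseteq(0,2)$ be a non-empty open interval. Shrinking it if necessary, we may assume that $\overline J\subset(0,2)$. Apply \cref{thm:main} to $\frac12x(2-x)\1_{(0,2)\setminus J}(x)\dd x$. The resulting operator satisfies $H_V\le2$, and both hypotheses on $\mu_V'$ hold outside $J$. It has no spectrum in $J$, so $V$ does not tend to zero.
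\end{proof}

\section{Consequences for Spectral Type}
\label{sec:conseq}

\subsection{Bounded and Decaying Potentials}

We fill the unused part of $(0,2)$ with an absolutely continuous measure. The required bounds on the potential then hold automatically.

\begin{proof}[Proof of \cref{thm:local}]
Let $\varepsilon=(1-\cE(\nu))/2$, and apply \cref{thm:main} to
$$
    \nu+\varepsilon\,x(2-x)\1_{(0,2)\setminus I}(x)\dd x.
$$
This gives a bounded $V$ with $H_V\le2$ and $\mu_V|_I=\nu$, proving (i). If $\nu'>0$ almost everywhere on $I$, then $V\to0$ by \cref{thm:rigid}(i). If $\int_I\log\nu'\dd x>-\infty$, then \eqref{eqn:szego} holds and $V\in\ell^2$ by \cref{thm:rigid}(ii). The converse in (iii) follows from \cref{prop:KS}, since the positive part of $\log\mu_V'$ is integrable.
\end{proof}

\subsection{Embedded Singular Spectrum on the Line}

The passage to the line in the next proof is the discrete form of the reflection argument in \cite[Section 5]{CC}.

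\begin{proof}[Proof of \cref{thm:lattice}\textup{(ii)}]
Apply \cref{thm:main} to the measure $c\,x(2-x)(\mathrm d\nu(x)+\mathrm dx)$ on $(0,2)$, where $c=1/(\nu((0,2))+2)$. Its singular part has the same null sets as $\nu$, and $V\in\ell^2(\N)$ by \cref{thm:rigid}(ii). This proves the assertion on $\N$.

Extend $V$ evenly to $\Z$, with $V(0)=0$. On odd sequences, the extended operator is unitarily equivalent to the half-line operator. On even sequences, $\delta_0$ is cyclic, and by \eqref{eqn:green} the Borel transform of its spectral measure is $-1/(z+2m_{\mu_V}(z))$. The density $\mu_V'$ is locally bounded away from zero on $(0,2)$. Hence $\operatorname{Im}m_{\mu_V}(x+iy)$ is bounded away from zero for $0<y<1$ and $x$ in any compact subset of $(0,2)$. The Borel transform for the even sequences is bounded on the same set, so they contribute no singular part in $(0,2)$.
\end{proof}

\subsection{Arbitrary Spectral Parts on Lattices}

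For a general $\nu$, reflection may create unwanted spectrum in $I$. We therefore attach a half-line with no positive spectrum, and compensate for its effect by means of the factor $\Psi_\kappa$ in \cref{prop:infinite}.

\begin{proof}[Proof of \cref{thm:lattice}\textup{(i)}]
We begin with $d=1$. After a translation, we may assume that $I\subset(\alpha,\beta)$ with $0<\alpha<\beta<2$. Put $\Lambda=1+2/\alpha^2$. For small $\varepsilon>0$, let $\lambda$ be the probability measure obtained by adding to $\varepsilon\nu$ a uniform measure on an interval of length $\varepsilon$ in $[\alpha,\beta]\setminus I$. The Herglotz function $h=-1/m_\lambda$ has the form
$$
    h(z)=z-c+m_\sigma(z),
$$
where $c$ is the mean of $\lambda$, and $\sigma$ is a measure on $[\alpha,\beta]$ whose mass is the variance of $\lambda$. This variance tends to zero with $\varepsilon$, so we can fix $\varepsilon$ with $\Lambda\cE(\sigma)\le1$. Inside the added interval we have $\operatorname{Im}h(x+i0)>0$. Thus $\sigma$ is not purely singular.

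Set $V(k)=-3$ for $k\le-1$. The spectral measure $\mu_-$ of $\delta_{-1}$ for this half-line is supported in $[-5,-1]$. For $\kappa\in\cP$, define
$$
    \phi_\kappa(z)=z+m_{\mu_-}(z)+m_\kappa(z)
$$
and
$$
    \Psi_\kappa(z)
    =\int\frac{\phi_\kappa(x)-\phi_\kappa(z)}{x-z}\dd\lambda(x)
    =1+\iint\frac{\mathrm d(\mu_-+\kappa)(y)\dd\lambda(x)}{(z-y)(x-y)}.
$$
Both functions are holomorphic off $(-\infty,0]$. We have $\Psi_\kappa\ge1$ on $(0,\infty)$ and $\Psi_\kappa\le\Lambda$ on $[\alpha,\beta]$. The kernel in the double integral is equicontinuous in $z\in[\alpha,\beta]$ and vanishes as $y\to-\infty$, so $\kappa\mapsto\Psi_\kappa$ is continuous into $C([\alpha,\beta])$. We may therefore apply \cref{prop:infinite}, after continuing $\Psi_\kappa|_{[\alpha,\beta]}$ to $[0,2]$ by its endpoint values. This defines $V$ on $\N$, with half-line spectral measure $\kappa+\Psi_\kappa\sigma$ for some $\kappa\in\cP$. By \cref{prop:SS}, this potential is bounded. From now on we omit the subscript $\kappa$.

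It remains to choose $V(0)$. The definition of $\Psi$ gives $h\Psi=\phi+h\int\phi(x)(x-z)^{-1}\dd\lambda(x)$. Hence the function $Z=h\Psi-\phi-m_{\Psi\sigma}$ has the two representations
\begin{align*}
    Z(z)&=h(z)\int\frac{\phi(x)}{x-z}\dd\lambda(x)-m_{\Psi\sigma}(z),\\
    Z(z)&=(z-c)\Psi(z)-\phi(z)+\int\frac{\Psi(z)-\Psi(x)}{x-z}\dd\sigma(x).
\end{align*}
The first is holomorphic off $[\alpha,\beta]$ and bounded at infinity. The second is holomorphic off $(-\infty,0]$ and real on $(0,\infty)$. By Liouville's theorem, $Z$ is a real constant. Set $V(0)=-Z$, and let $H$ be the resulting operator on $\ell^2(\Z)$. By \eqref{eqn:green},
$$
    \ip{(H-z)^{-1}\delta_0}{\delta_0}
    =-\frac1{Z+\phi(z)+m_{\Psi\sigma}(z)}
    =-\frac1{h(z)\Psi(z)}
    =\frac{m_\lambda(z)}{\Psi(z)}.
$$
Since $1/\Psi$ is analytic and positive on $(0,\infty)$, the spectral measure of $\delta_0$ equals $\lambda/\Psi$ there. On $I$ it equals $\varepsilon\nu/\Psi$, which has the same null sets as $\nu$.

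To finish the case $d=1$, we check that $\1_I(H)\delta_0$ is cyclic for the part of $H$ in $I$. Let $f$ belong to the range of $\1_I(H)$, and suppose that $(H^jf)(0)=0$ for all $j\ge0$. Denote by $f_\pm$ and $H_\pm$ the restrictions of $f$ and $H$ to the positive and negative sites. By induction, $H^jf=H_-^jf_-\oplus0\oplus H_+^jf_+$. The spectral measure of $f$ is therefore the sum of those of $f_-$ and $f_+$. It is supported in $I$, while $H_-\le-1$, so $f_-=0$. Then $(H_+^jf_+)(1)=(H^{j+1}f)(0)=0$ for all $j$, and $f_+=0$ because $\delta_1$ is cyclic for $H_+$.

Now let $d\ge2$, and choose $g>\|H\|+2(d-1)$. Let $H'$ be the Schr\"odinger operator on $\ell^2(\Z^{d-1})$ with potential $g\delta_0$. As a rank-one perturbation of the free operator, it has a simple eigenvalue $e\ge g$, and the rest of its spectrum lies in $(-\infty,2(d-1)]$. The operator $H\otimes1+1\otimes(H'-e)$ is a Schr\"odinger operator on $\ell^2(\Z^d)$ with bounded potential. It is unitarily equivalent to the direct sum of $H$ and an operator bounded above by $\|H\|+2(d-1)-g<0$. Its part in $I$ is thus unitarily equivalent to that of $H$.
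\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS}
J.~Avron, R.~Seiler, and B.~Simon.
The index of a pair of projections.
\emph{J. Funct. Anal.}, 120:220--237, 1994.

\bibitem{CLL}
J.~Chu, W.~Liu, and K.~Lyu.
Optimal bounds for embedded eigenvalues of one-dimensional discrete Schr\"odinger operators with decaying potentials.
arXiv:2609.03224, 2026.

\bibitem{CC}
M.~J. Colbrook and G.~Coote.
Sharp computational bounds for spectral types of Schr\"odinger operators.
arXiv:2609.08945, 2026.

\bibitem{DHKS}
D.~Damanik, D.~Hundertmark, R.~Killip, and B.~Simon.
Variational estimates for discrete Schr\"odinger operators with potentials of indefinite sign.
\emph{Comm. Math. Phys.}, 238:545--562, 2003.

\bibitem{DK}
D.~Damanik and R.~Killip.
Half-line Schr\"odinger operators with no bound states.
\emph{Acta Math.}, 193:31--72, 2004.

\bibitem{Deimling}
K.~Deimling.
\emph{Nonlinear Functional Analysis}.
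Springer, 1985.

\bibitem{Denisov03}
S.~A. Denisov.
On the coexistence of absolutely continuous and singular continuous components of the spectral measure for some Sturm--Liouville operators with square summable potential.
\emph{J. Differential Equations}, 191:90--104, 2003.

\bibitem{Denisov04}
S.~A. Denisov.
On Rakhmanov's theorem for Jacobi matrices.
\emph{Proc. Amer. Math. Soc.}, 132:847--852, 2004.

\bibitem{Friedland}
S.~Friedland.
Inverse eigenvalue problems.
\emph{Linear Algebra Appl.}, 17:15--51, 1977.

\bibitem{GL}
I.~M. Gelfand and B.~M. Levitan.
On the determination of a differential equation from its spectral function.
\emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 15:309--360, 1951.

\bibitem{Hadeler}
K.~P. Hadeler.
Ein inverses Eigenwertproblem.
\emph{Linear Algebra Appl.}, 1:83--101, 1968.

\bibitem{Hur}
I.~Hur.
The $m$-functions of discrete Schr\"odinger operators are sparse compared to those for Jacobi operators.
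arXiv:1703.03494, 2017.

\bibitem{HMR}
I.~Hur, M.~McBride, and C.~Remling.
The Marchenko representation of reflectionless Jacobi and Schr\"odinger operators.
\emph{Trans. Amer. Math. Soc.}, 368:1251--1270, 2016.

\bibitem{JL}
S.~Jitomirskaya and Y.~Last.
Power-law subordinacy and singular spectra. I. Half-line operators.
\emph{Acta Math.}, 183:171--189, 1999.

\bibitem{KS}
R.~Killip and B.~Simon.
Sum rules for Jacobi matrices and their applications to spectral theory.
\emph{Ann. of Math. (2)}, 158:253--321, 2003.

\bibitem{Kiselev}
A.~Kiselev.
Imbedded singular continuous spectrum for Schr\"odinger operators.
\emph{J. Amer. Math. Soc.}, 18:571--603, 2005.

\bibitem{LS}
Y.~Last and B.~Simon.
The essential spectrum of Schr\"odinger, Jacobi, and CMV operators.
\emph{J. Anal. Math.}, 98:183--220, 2006.

\bibitem{Liu}
W.~Liu.
Criteria for embedded eigenvalues for discrete Schr\"odinger operators.
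\emph{Int. Math. Res. Not.}, 2021(20):15803--15832, 2021.

\bibitem{MM}
A.~S. Mikhaylov and V.~S. Mikhaylov.
Dynamical inverse problem for Jacobi matrices.
arXiv:1704.02481, 2017.

\bibitem{NY}
S.~N. Naboko and S.~I. Yakovlev.
On the point spectrum of discrete Schr\"odinger operators.
\emph{Funct. Anal. Appl.}, 26:145--147, 1992.

\bibitem{Remling}
C.~Remling.
The absolutely continuous spectrum of Jacobi matrices.
\emph{Ann. of Math. (2)}, 174:125--171, 2011.

\bibitem{SS}
B.~Simon and T.~Spencer.
Trace class perturbations and the absence of absolutely continuous spectra.
\emph{Comm. Math. Phys.}, 125:113--125, 1989.

\bibitem{Teschl}
G.~Teschl.
\emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}.
American Mathematical Society, 2000.

\bibitem{Zlatos}
A.~Zlato\v{s}.
Sparse potentials with fractional Hausdorff dimension.
\emph{J. Funct. Anal.}, 207:216--252, 2004.

\end{thebibliography}

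\end{document}
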